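# Five points on the sphere: the square pyramid is optimal for every Riesz exponent beyond the phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bondarenko, Hardin and Saff proved that five-point minimizers of the Riesz $s$-energy on $S^2$ converge to a square pyramid as $s\to\infty$. Schwartz proved that the minimizer changes from the triangular bipyramid to a square pyramid at $s_*=15.048\ldots$, and remains a square pyramid for $s<15+25/512$. We prove that a square pyramid is the unique minimizer for every $s>s_*$. This completes the solution of the five-point Riesz problem. We also disprove the conjecture that a bipyramid or a square pyramid is optimal for every completely monotonic potential. The proofs are not computer-assisted, and the few numerical values used can be checked on a pocket calculator.

## 1. Introduction

For $s>0$ and a configuration $X$ of five distinct points $x_1,\dots,x_5\in S^2$, let
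$$E_s(X)=\sum_{i\ne j}|x_i-x_j|^{-s},\qquad \mathcal E_s=\min_X E_s(X).$$
For $u,v\in(-1,1)$ put
$$X(u,v)=\Big\{(0,0,1),\ \big(\pm\sqrt{1-u^2},0,-u\big),\ \big(0,\pm\sqrt{1-v^2},-v\big)\Big\}.$$
The triangular bipyramid is $\mathrm{BP}=X(\frac12,0)$, and the square pyramids are the configurations $X(w,w)$. Throughout,
$$p=s/2,\qquad r=p+1.$$
Let $w_s$ be the unique root in $(0,1)$ of
$$(1-w)^r=2(1+2^{-r})\,w, \tag{1}$$
and let $\mathrm{SBP}(s)=X(w_s,w_s)$.

### Previous results

Numerical experiments, beginning with Melnyk, Knop and Smith [7], indicate that BP is optimal up to $s\approx15.048$ and that a square pyramid is optimal for all larger $s$ (see also [8]). The following has been proved.

* BP is optimal for the logarithmic energy (Dragnev, Legg and Townsend [4]) and for $s=1,2$ (Schwartz [9], computer-assisted).
* As $s\to\infty$, minimizers converge up to isometry to $X(0,0)$, and $2^{s/2}\mathcal E_s\to8$ (Bondarenko, Hardin and Saff [1]).
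* There is a number $s_*=15.048077\ldots$ such that BP is the unique minimizer for $0<s<s_*$, both BP and a square pyramid are minimizers at $s_*$, and a square pyramid is the unique minimizer for $s_*<s<15+\frac{25}{512}=15.0488\ldots$ (Schwartz [10], computer-assisted).

To my knowledge, the minimizer was not known for any $s>15+\frac{25}{512}$.

### New results

**Theorem 1.** *For $s\ge15$, every local minimizer of $E_s$ is congruent to $\mathrm{BP}$ or to $\mathrm{SBP}(s)$. There is a number $s_*\in(15,16)$ such that the global minimizers are, up to congruence,*

* *$\mathrm{BP}$ alone, if $15\le s<s_*$;*
* *$\mathrm{BP}$ and $\mathrm{SBP}(s)$, if $s=s_*$;*
* *$\mathrm{SBP}(s)$ alone, for every $s>s_*$.*

*For $s\ge s_*$ we have $\mathcal E_s=2^{2-s/2}\,w_s^{-1}(1+w_s)^{1-s/2}$. As $s\to\infty$,*
$$w_s\sim\frac{2\ln s}{s},\qquad 2^{s/2}\mathcal E_s=8+(16+o(1))\frac{\ln^2s}{s}.$$

Theorem 1 contains both limit theorems of [1]. Its proof does not use [10], but its threshold is necessarily Schwartz's $s_*$. Together, the two results determine the minimizers for all $s>0$.

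The main step is a symmetry theorem valid for every positive exponent.

**Theorem 2.** *Let $s>0$. Every non-coplanar critical configuration of $E_s$ is congruent to some $X(u,v)$. Every local minimizer is congruent to $\mathrm{BP}$ or to some $X(u,v)$ with $0<v\le u<\frac12$.*

A conjecture stated in Cohn's ICM address [2] asserts that BP or a square pyramid is optimal for every completely monotonic function of the squared distance. It is false.

**Theorem 3.** *There is a sum of two Gaussian potentials, with positive coefficients, for which neither $\mathrm{BP}$ nor any square pyramid minimizes the five-point energy.*

Counterexamples to analogous conjectures for eight and ten points appear in [6].

Section 2 starts from the low rank of the matrix of force equations, an idea used by Dragnev and Musin [5] for the logarithmic energy. Our "twins" are the mirror-related points of Dragnev [3]. The family $X(u,v)$ also occurs in [10], where it is reached by symmetrization on a small region of configuration space.

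## 2. Symmetry of critical configurations

Put $D_{ij}=1-x_i\cdot x_j$. We work with
$$E=\sum_{i<j}D_{ij}^{-p}=2^{p-1}E_s .$$
Let $X$ be critical, and define a symmetric matrix $\Omega$ by
$$\Omega_{ij}=D_{ij}^{-r}\quad(i\ne j),\qquad \Omega_{ii}=-\sum_{j\ne i}\Omega_{ij}\,x_i\cdot x_j .$$
Criticality says that $\sum_j\Omega_{ij}x_j=0$ for all $i$. That is, the rows of $\Omega$ lie in
$$K=\Big\{c\in\mathbb R^5:\ \sum_k c_kx_k=0\Big\}.$$
If the points move along geodesics with initial velocities $\xi_i\perp x_i$, differentiating twice gives
$$\frac{E''}{p}=\sum_{i<j}rD_{ij}^{-r-1}(\xi_i\cdot x_j+x_i\cdot\xi_j)^2+\sum_{i,j}\Omega_{ij}\,\xi_i\cdot\xi_j . \tag{2}$$

For $c\in K$ and every $i$,
$$\sum_kD_{ik}c_k=\sum_kc_k. \tag{3}$$
Subtracting two of these identities gives
$$D_{ij}(c_j-c_i)=\sum_{k\ne i,j}(D_{jk}-D_{ik})\,c_k. \tag{4}$$

Call $x_i$ and $x_j$ *twins* if $D_{ik}=D_{jk}$ for all $k\ne i,j$. By (4), twins satisfy $c_i=c_j$ for all $c\in K$. Now take $c_k=\Omega_{jk}-\Omega_{ik}$ in (4). Since $y\mapsto y^{-r}$ is strictly decreasing, we obtain
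$$\Omega_{ii}+\Omega_{jj}-2\Omega_{ij}\le0,\quad\text{with equality if and only if $x_i,x_j$ are twins.} \tag{5}$$

**Lemma 4.** *If $X$ is coplanar, it is not a local minimizer. If $X$ is not coplanar, there are $a,z\in K$ with all $a_i>0$, $z\neq0$, $\sum z_i=0$, and*
$$\Omega_{ij}=a_ia_j-z_iz_j\quad\text{for all } i,j .$$

*Proof.* Let $\mathbf 1=(1,\dots,1)^T$. By (3), $(\Omega\mathbf 1)_i=\sum_{k\ne i}D_{ik}^{-p}>0$. Hence $a=\Omega\mathbf 1/\sqrt{\mathbf 1^T\Omega\mathbf 1}$ is a positive vector in $K$.

If $X$ is coplanar, it therefore lies on a great circle. The plane bisecting $x_1x_2$ meets that circle in only two points, so $x_1,x_2$ are not twins. Let $\xi_1=-\xi_2$ be a unit normal to the plane of $X$, and let the other $\xi_i$ vanish. Then (2) is negative by (5).

If $X$ is not coplanar, then $\dim K=2$, and $K\cap\mathbf 1^\perp$ is spanned by a single vector $z$. The rows of the symmetric matrix $\Omega-aa^T$ lie in $K\cap\mathbf 1^\perp$, so $\Omega=aa^T+\eta zz^T$ for some real $\eta$. If $\eta\ge0$, then (5) makes every pair a pair of twins. Every vector in $K$ is then constant, contradicting $\dim K=2$. So $\eta<0$, and we rescale $z$. ∎

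From now on $X$ is not coplanar. By (5), $x_i,x_j$ are twins exactly when $z_i=z_j$, and otherwise $|a_i-a_j|<|z_i-z_j|$.

No point of a sphere is a convex combination of other points of the sphere. So $z$ has at least two positive and at least two negative entries. After relabelling, and replacing $z$ by $-z$ if necessary,
$$z_4,z_5<0\le z_1\le z_2\le z_3 .$$

**Lemma 5.** *The points $x_4$ and $x_5$ are twins.*

*Proof.* Put $\varepsilon=1/r\in(0,1)$, $y_i=z_i/a_i$, $m_i=a_i^{1-\varepsilon}$ and $S=\sum a_i$. For $i\neq k$ we have $y_iy_k<1$ and $D_{ik}=(a_ia_k)^{-\varepsilon}(1-y_iy_k)^{-\varepsilon}$. Applying (3) to $z$ and to $a$ gives
$$\sum_{k\ne i}\frac{m_ky_k}{(1-y_iy_k)^{\varepsilon}}=0,\qquad \sum_{k\ne i}\frac{m_k}{(1-y_iy_k)^{\varepsilon}}=Sa_i^{\varepsilon}. \tag{6}$$
Let $\alpha=-y_4>0$ and $\beta=-y_5>0$, so that $\alpha\beta<1$, and put $q=(1-\alpha\beta)^{-\varepsilon}$. For $i=4,5$ the first equation in (6) reads
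$$q\alpha\beta\,m_5=\sum_{k\le3}\frac{m_k\,\alpha y_k}{(1+\alpha y_k)^\varepsilon},\qquad q\alpha\beta\,m_4=\sum_{k\le3}\frac{m_k\,\beta y_k}{(1+\beta y_k)^\varepsilon}. \tag{7}$$
Substituting into the second equation gives
$$Sa_4^\varepsilon=\sum_{k\le3}m_k\frac{1+y_k/\beta}{(1+\alpha y_k)^\varepsilon},\qquad Sa_5^\varepsilon=\sum_{k\le3}m_k\frac{1+y_k/\alpha}{(1+\beta y_k)^\varepsilon}. \tag{8}$$

Suppose $\alpha>\beta$. The function $y(1+y)^{-\varepsilon}$ is strictly increasing for $y\geq 0$, so (7) gives $a_5>a_4$. On the other hand, $\alpha\beta<1$ implies $\beta+1/\beta>\alpha+1/\alpha$. Hence, for $y\ge0$,
$$\frac{1+y/\beta}{1+y/\alpha}\ge\frac{1+\alpha y}{1+\beta y}\ge\Big(\frac{1+\alpha y}{1+\beta y}\Big)^{\varepsilon}.$$
Now (8) gives $a_4\ge a_5$, a contradiction. By symmetry $\alpha=\beta$. Then (7) gives $a_4=a_5$, and so $z_4=z_5$. ∎

Since $a_4^2-z_4^2=\Omega_{45}>0$, we can define $\nu,\mu\in K$ by
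$$\nu=\frac{a_4a-z_4z}{\sqrt{\Omega_{45}}},\qquad \mu=\frac{a_4z-z_4a}{\sqrt{\Omega_{45}}}.$$
Then $\Omega_{ij}=\nu_i\nu_j-\mu_i\mu_j$ and $\mu_4=\mu_5=0$. In particular $\Omega_{i4}=\nu_4\nu_i$, and all $\nu_i$ are positive. Because $a_4>|z_4|$ and $|a_i-a_j|\le|z_i-z_j|$, we have
$$0<\mu_1\le\mu_2\le\mu_3 .$$
By (5), $|\nu_i-\nu_j|<|\mu_i-\mu_j|$ unless $x_i,x_j$ are twins.

**Lemma 6.** *If $x_2,x_3$ are not twins, then $x_1,x_2$ are twins and $X$ is not a local minimizer.*

*Proof.* For $k\in\{1,2,3\}$, let $i<j$ be the other two elements of $\{1,2,3\}$. Define:

* $h_k>0$, the absolute slope of the chord of $y\mapsto y^{-r}$ between $D_{ik}$ and $D_{jk}$;
* $g_k>0$, the absolute slope of the chord of $y\mapsto2\nu_4(\nu_4y)^{-1/r}$ between $\nu_i$ and $\nu_j$.

When the endpoints coincide, use the tangent. Thus
$$\Omega_{ik}-\Omega_{jk}=h_k(D_{jk}-D_{ik}),\qquad 2\nu_4(D_{i4}-D_{j4})=g_k(\nu_j-\nu_i). \tag{9}$$
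Put
$$\Delta_k=h_kD_{ij}-\mu_k^2+\frac{\nu_k^2D_{ij}}{D_{ij}+g_k}=h_kD_{ij}+\Omega_{kk}-\frac{\nu_k^2\,g_k}{D_{ij}+g_k}.$$

Applying (4) to $\mu$ and to $\nu$ gives
$$D_{ij}(\mu_j-\mu_i)=\mu_k(D_{jk}-D_{ik}),\qquad (D_{ij}+g_k)(\nu_j-\nu_i)=\nu_k(D_{jk}-D_{ik}). \tag{10}$$
Since $\mu_1\le\mu_2<\mu_3$, it follows that
$$D_{12}<D_{13}\le D_{23},\qquad \nu_1\le\nu_2<\nu_3. \tag{11}$$
Inserting (9) and (10) into $\Omega_{ik}-\Omega_{jk}=\mu_k(\mu_j-\mu_i)-\nu_k(\nu_j-\nu_i)$ gives $\Delta_k(D_{jk}-D_{ik})=0$. So $\Delta_k=0$ unless $x_i,x_j$ are twins. In particular, $\Delta_2=0$.

We compare $\Delta_3$ with $\Delta_2$ term by term. The two functions defining $h_k$ and $g_k$ are decreasing and strictly convex, so (11) gives $h_3<h_2$ and $g_3>g_2$. Hence
$$h_3D_{12}<h_2D_{13},\qquad \frac{\nu_3^2g_3}{D_{12}+g_3}>\frac{\nu_2^2g_2}{D_{13}+g_2}.$$
For the remaining term, let $\sigma=(\nu_3-\nu_2)/(\mu_3-\mu_2)\in(0,1)$. The inequality $\Omega_{12}>\Omega_{13}$ says that $\mu_1>\sigma\nu_1$. For $j=2,3$ we have $\mu_j-\mu_1\ge\nu_j-\nu_1\ge0$, and so $\mu_j>\sigma\nu_j$. Therefore
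$$\Omega_{22}-\Omega_{33}=(\mu_3-\mu_2)\big(\mu_2+\mu_3-\sigma(\nu_2+\nu_3)\big)>0 .$$
Thus $\Delta_3<\Delta_2=0$, and $x_1,x_2$ are twins.

The unit vector $e$ in the direction of $x_1-x_2$ is now orthogonal to $x_3,x_4,x_5$, and $(e\cdot x_1)^2=(e\cdot x_2)^2=D_{12}/2$. Also $h_3=rD_{13}^{-r-1}$ and $g_3=2\nu_4^2D_{14}^{r+1}/r$. In (2) take
$$\xi_1=\xi_2=0,\qquad \xi_3=e,\qquad \xi_4=\xi_5=\frac{\zeta}{2\nu_4}\,e .$$
This gives
$$E''/p=h_3D_{12}+D_{12}\zeta^2/g_3+(\nu_3+\zeta)^2-\mu_3^2 .$$
The minimum over $\zeta\in\mathbb R$ is $\Delta_3<0$, so $X$ is not a local minimizer. ∎

**Proof of Theorem 2.** By Lemmas 5 and 6, a non-coplanar critical configuration has two disjoint pairs of twins. The difference of two twins is orthogonal to their sum and to the other three points. So the two difference vectors and the fifth point are mutually orthogonal, and both sums are multiples of the fifth point. Hence the configuration is congruent to some $X(u,v)$.

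The energy of $X(u,v)$ is
$$E(u,v)=\frac2{(1+u)^{p}}+\frac2{(1+v)^{p}}+\frac4{(1-uv)^{p}}+\frac1{(2-2u^2)^{p}}+\frac1{(2-2v^2)^{p}} .$$
Put
$$t=uv,\qquad \gamma=(1-t)^r,\qquad \rho(x)=2x(2-2x)^{-r},\qquad A(x)=\frac{1-\rho(x)}{(1+x)^{r}}.$$
Then $\partial_uE=2p\,(2v/\gamma-A(u))$, and symmetrically for $v$. The critical equations are therefore
$$2v=\gamma A(u),\qquad 2u=\gamma A(v). \tag{12}$$
Note that $A(x)$ has the sign of $1-2x$ on $(-1,1)$.

A local minimizer is not coplanar by Lemma 4, and its points $x_2,x_3$ are twins by Lemma 6. Since $\mu\in K$, we have $\mu_1x_1+\mu_2(x_2+x_3)=0$. The parameter of this pair is thus $u=\mu_1/(2\mu_2)\in(0,\frac12]$. By (12), either $(u,v)=(\frac12,0)$ or $u,v\in(0,\frac12)$. Finally, $X(u,v)$ and $X(v,u)$ are congruent. ∎

## 3. Excluding local minima with $u\ne v$

Suppose that $X(u,v)$ is a local minimizer with $0<v\le u<\frac12$. Put
$$\lambda=-\ln(1-\rho),\qquad \tau(x)=-\frac{xA'(x)}{A(x)}=\frac{rx}{1+x}+x\lambda'(x),\qquad \kappa=\frac{rt}{1-t}.$$
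By (12), the numbers $u^2E_{uu}$, $v^2E_{vv}$ and $uvE_{uv}$ equal $4pt/\gamma$ times $\tau(u)+\kappa$, $\tau(v)+\kappa$ and $1+\kappa$, respectively. Hence
$$(\tau(u)+\kappa)(\tau(v)+\kappa)\ge(1+\kappa)^2. \tag{13}$$

On $[0,\frac12)$ define
$$C(x)=\frac{1-2x}{A(x)},\qquad\text{so that}\qquad \frac{xC'(x)}{C(x)}=\tau(x)-\frac{2x}{1-2x}. \tag{14}$$
We have $C(x)=(1+x)^r/b(x)$, where
$$b(x)=\frac{1-\rho(x)}{1-2x}=(2-2x)^{-r}+r\int_0^1\big(1+y(1-2x)\big)^{-r-1}dy .$$
Sums and integrals of increasing log-convex functions are increasing and log-convex. So $b'/b$ is nonnegative and increasing, and
$$(1+x)\frac{C'(x)}{C(x)}=r-(1+x)\frac{b'(x)}{b(x)}\quad\text{is decreasing on }[0,\tfrac12). \tag{15}$$

**Proposition 7.** *If $s\ge15$, that is, $r\ge8.5$, then $u=v$.*

*Proof.* Suppose $v<u$. By (12),
$$v\le\tfrac12(1+u)^{-8.5}. \tag{16}$$

**Case 1: $u\le\frac14$.** We show that (12) has no solution in this case.

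Let $G_r(x)=(1-2x)(1+x)^r$, and write $G_r[0,v,u]$ for its second divided difference. By (12),
$$1-t\,G_r[0,v,u]=\frac{uG_r(v)-vG_r(u)}{u-v}=\gamma\Big(1+\frac{(1-2u)\rho(u)-(1-2v)\rho(v)}{2(u-v)}\Big).$$
The function $(1-2x)\rho(x)$ increases on $[0,\frac14]$, so the right side is at least $\gamma\ge1-rt$. Thus
$$G_r[0,v,u]\le r. \tag{17}$$

The Hermite–Genocchi formula gives
$$G_r[0,v,u]=\iint_{y_1,y_2\ge0,\ y_1+y_2\le1}G_r''(y_1u+y_2v)\,dy_1\,dy_2, \tag{18}$$
where
$$G_r''(x)/r=(1+x)^{r-2}\big(r-5-2(r+1)x\big).$$
For $0\le x\le\frac14$ and $r\ge8.5$, the last expression increases with $r$. Indeed, its $r$-derivative is $(1+x)^{r-2}$ times
$$\big(r-5-2(r+1)x\big)\ln(1+x)+1-2x\ \ge\ -\tfrac54\cdot\tfrac14+\tfrac12>0 .$$
To contradict (17), it therefore suffices to show that $G[0,v,u]>8.5$ for $G=G_{8.5}$.

We have $u+v\le\frac13$. This is clear if $u\le\frac16$. On $[\frac16,\frac14]$ it follows from (16) by convexity, since $(7/6)^{8.5}>3$ and $(5/4)^{8.5}>6$. So $(u,v)$ lies in the convex pentagon with vertices
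$$(0,0),\quad(\tfrac14,0),\quad(\tfrac14,\tfrac1{12}),\quad(\tfrac1{12},\tfrac14),\quad(0,\tfrac14).$$
Moreover,
$$G_r^{(4)}(x)=r(r-1)(r-2)(1+x)^{r-4}\big(r-11-2(r+1)x\big)$$
is negative for $r=8.5$ and $x\ge0$. By (18), $G[0,v,u]$ is a symmetric concave function of $(u,v)$. It suffices to check the first three vertices.

At $(0,0)$ the value is $G''(0)/2=14.875$. At the others it is $(W(u)-W(v))/(u-v)$, where $W(x)=(G(x)-1)/x$. We have
$$W(0)=6.5,\qquad W(\tfrac14)=2(\tfrac54)^{8.5}-4>9.3,\qquad W(\tfrac1{12})=10(\tfrac{13}{12})^{8.5}-12<7.8 .$$
The values at $(\frac14,0)$ and $(\frac14,\frac1{12})$ thus exceed $11$ and $9$. This contradicts (17).

**Case 2: $\frac14<u<\frac12$.** We derive incompatible lower and upper bounds for $C(u)$. Put
$$L=-\ln(2u)\in(0,\ln2),\qquad \theta=\frac u{1+u}\in(\tfrac15,\tfrac13),\qquad \vartheta=\frac{\theta}{1.002}.$$

*Step 1: two consequences of (12).* We claim that
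$$\tau(v)+\kappa\le L,\qquad \kappa\ge rt\ge\vartheta L. \tag{19}$$
By (16), $v<\frac1{13}$. Since $(24/13)^{8.5}>182$, we get $\rho(v)<v/91$. Writing $\rho=\rho(v)$, it follows that
$$\rho\le\lambda(v)\le\frac{\rho}{1-\rho}<\frac v{90},\qquad v\lambda'(v)-\lambda(v)\le\frac\rho{1-\rho}\Big(\rho+\frac{rv}{1-v}\Big)\le\frac{rv^2}{45}.$$
Let $\phi(x)=\ln\frac{1+x}{1-ux}$. On $[0,\frac1{13}]$ we have $\phi''\le-(\frac{13}{14})^2+(\frac{13}{25})^2<-\frac12$. Hence
$$\phi(v)\le(1+u)v,\qquad \phi(v)-v\phi'(v)\ge v^2/4 .$$
The second equation in (12) says that $L=r\phi(v)+\lambda(v)$, while $\tau(v)+\kappa=rv\phi'(v)+v\lambda'(v)$. This proves the first claim. The second follows from
$$L\le r(1+u)v+v/90\le1.002\,r(1+u)v .$$

*Step 2: one-variable inequalities.* The inequality $\coth y\le1/y+y/3$ for $y>0$, and its integrated form, give
$$\frac1{e^L-1}\le\frac1L-\frac12+\frac L{12},\qquad \frac{1-e^{-L}}L\le e^{-L/2+L^2/24}. \tag{20}$$
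Regard $u$ and $\theta$ as functions of $L\in[0,\ln2]$, so that $u'=-u$ and $\theta'=-\theta(1-\theta)$. Put
$$\chi(L)=\frac L2-\frac{L^2}{24}+L\theta+\frac52\ln\frac{1+u}{3/2}.$$
Then
$$\chi'=\frac12-\frac L{12}-\frac32\theta-L\theta(1-\theta),\qquad \chi''=\theta(1-\theta)\Big(\frac12+L(1-2\theta)\Big)-\frac1{12}.$$
If $\theta\ge\frac14$, then $\chi''\ge\frac3{32}-\frac1{12}>0$. If $\theta\le\frac14$, then $L\ge\ln\frac32>0.4$, and $\chi''\ge0.16\cdot0.7-\frac1{12}>0$. Since $\chi(0)=\chi'(0)=0$, we conclude that $\chi\ge0$ and $\chi'\ge0$.

*Step 3: the lower bound.* The expression $(1+\kappa)^2/L-\kappa$ increases with $\kappa\geq0$. So (13) and (19) give
$$\tau(u)\ge\frac{(1+\vartheta L)^2}{L}-\vartheta L=\frac1L+2\vartheta-L\vartheta(1-\vartheta)\ge\frac1L+1.996\,\theta-L\theta(1-\theta).$$
Since $2u/(1-2u)=1/(e^L-1)$, formulas (14) and (20) yield
$$\frac{uC'(u)}{C(u)}\ge\chi'(L)+3.496\,\theta\ge3.496\,\theta .$$
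By (15), $(1+x)C'(x)/C(x)\ge3.496$ on all of $[\frac14,u]$. Integrating, and using $0.004\ln\frac65<0.001$, we obtain
$$C(u)\ge e^{-0.001}\,C(\tfrac14)\Big(\frac{1+u}{5/4}\Big)^{7/2}. \tag{21}$$

*Step 4: the upper bound.* By (12), $C(u)=\gamma(1-e^{-L})/(2v)$. By (19),
$$\gamma\le e^{-rt}\le e^{-\vartheta L}\le e^{0.001-\theta L},\qquad \frac1v\le\frac{1.002\,r(1+u)}{L}.$$
With (20) and $\chi\ge0$, this gives
$$C(u)\le e^{0.003}\,\frac{r(1+u)}2\,e^{-L/2+L^2/24-\theta L}\le e^{0.003}\,\frac{3r}4\Big(\frac{1+u}{3/2}\Big)^{7/2}. \tag{22}$$

*Step 5: the contradiction.* Since $C(\frac14)=(5/4)^r/(2-(2/3)^r)$, inequalities (21) and (22) imply
$$R(r):=\frac{4\,(6/5)^{7/2}\,(5/4)^r}{3r\,\big(2-(2/3)^r\big)}\le e^{0.004}<1.005 .$$
However, for $r\ge8.5$,
$$(\ln R)'=\ln\frac54-\frac1r-\frac{\ln(3/2)}{2(3/2)^r-1}>0.22-0.12-0.01>0,$$
and
$$R(8.5)=\frac{(5/4)^5(3/2)^{7/2}}{6.375\,\big(2-(2/3)^{8.5}\big)}>\frac{12.614}{12.547}>1.005 .$$
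This is a contradiction. ∎

## 4. Proof of Theorem 1

For $u=v=w$, the system (12) is equivalent to (1). So Theorem 2 and Proposition 7 show that, for $s\ge15$, every local minimizer is congruent to BP or $\mathrm{SBP}(s)$. A global minimizer exists by compactness and lower semicontinuity. It remains to compare the two energies
$$T(p)=E(\tfrac12,0)=6+3(\tfrac23)^p+2^{-p}$$
and
$$P(p)=E(w,w)=4(1+w)^{-p}+4(1+2^{-r})(1-w^2)^{-p},\qquad w=w_s .$$
By (1), the second term of $P$ equals $2w^{-1}(1-w)(1+w)^{-p}$. Hence
$$P(p)=\frac2{w(1+w)^{p-1}}=4(1+2^{-r})\,\frac{1+w}{1-w}\,(1-w^2)^{-p}. \tag{23}$$

**The difference $P-T$ is strictly decreasing for $p\ge7.5$.** Since $w$ is a critical point of $E(w,w)$, we may differentiate in $p$ with $w$ held fixed:
$$P'=(1+w)^{-p}\Big(-4\ln(1+w)-\frac{2(1-w)}w\ln(1-w^2)\Big)-2^{1-p}(1-w^2)^{-p}\ln2 .$$
Use $\ln(1+w)\ge\frac w{1+w}$, $-\ln(1-w^2)\le\frac{w^2}{1-w^2}$, and $(1+w)^{-r}\ge(1-w)^r>2w$. These give
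$$P'\le-2w(1+w)^{-r}-2^{1-p}\ln2<-4w^2-2^{1-p}\ln2 .$$

Next, $w>1/p$ by (1). Indeed, $(1-1/p)^{p+1}$ is increasing and exceeds $0.29$ at $p=7.5$, whereas $2(1+2^{-r})/p<0.27$. Also, $p^2(2/3)^p$ is decreasing for $p\ge7.5$ and is less than $2.7$ there. Therefore
$$p^2(P-T)'<-4+3\cdot2.7\,\ln\tfrac32<0 .$$

**The difference changes sign between $s=15$ and $s=16$.** At $s=15$ we have $w<0.13932$, because
$$0.86068^{8.5}<0.27936<2(1+2^{-8.5})\cdot0.13932 .$$
So (23) gives $P>6.149$, while $T=6.14888\ldots$.

At $s=16$ we have $w>0.135$, because
$$0.865^9>0.271>2(1+2^{-9})\cdot0.135 .$$
So (23) gives $P<6.11$, while $T>6.12$.

This proves the classification of global minimizers. The formula for $\mathcal E_s=2^{1-p}P$ follows from (23). Finally, (1) gives $w_s\sim(\ln r)/r\sim2(\ln s)/s$. The last expression in (23) then gives
$$\ln(P/4)\sim pw_s^2\sim\frac{2\ln^2s}{s}.$$
Since $2^{s/2}\mathcal E_s=2P$, the expansion follows. ∎

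## 5. A short proof for Thomson's five-electron problem

Theorem 2 also gives a proof by hand of Schwartz's theorem [9] for $s=1,2$, extended to local minimizers.

**Proposition 8.** *For $0<s\le5$, every local minimizer of $E_s$ is congruent to $\mathrm{BP}$.*

*Proof.* Here $1<r\le3.5$. Suppose $X(u,v)$ is a local minimizer with $0<v\le u<\frac12$. We claim that some $x_0\in[v,u]$ satisfies
$$C'(x_0)\ge\frac{C(v)-\gamma}{v}. \tag{24}$$
If $v<u$, then (12) shows that the right side equals $(C(u)-C(v))/(u-v)$, and the mean value theorem applies. If $v=u$, then (13) gives $\tau(v)\ge1$, which is (24) by (12) and (14).

By strict convexity, $(1-x)^r-2^{1-r}x<1-2x$ on $(0,\frac12)$. Equivalently, $C(x)>(1-x^2)^r$. Hence $C(v)>\gamma$, and so $C'(x_0)>0$. By (15), on $[0,x_0]$ we have
$$0<(1+x)\,C'/C\le C'(0)=r-2+2^{1-r}<\sqrt r .$$
The last inequality holds at $r=1$ and $r=3.5$, and hence in between by convexity.

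Since $b$ is log-convex, $(\ln C)''\le-r/(1+x)^2$. It follows that $C''<0$ on $[0,x_0]$. As $C(0)=1$, we get $C'(x_0)\le(C(v)-1)/v$. This contradicts (24), because $\gamma<1$. ∎

## 6. Proof of Theorem 3

Let
$$f(y)=e^{40y}+e^{100000\,y-20},\qquad F(X)=\sum_{i<j}f(x_i\cdot x_j).$$
Since $x_i\cdot x_j=1-|x_i-x_j|^2/2$, this potential is a positive combination of two Gaussians. In particular, it is completely monotonic in the squared distance.

The bipyramid has six orthogonal pairs, so $F(\mathrm{BP})>6$.

For a square pyramid, $F(X(w,w))>4f(-w)+4f(w^2)$. If $w\le0.015$, this exceeds $4e^{-0.6}+4>6$. If $w>0.015$, both terms of $f(w^2)$ exceed $1$, so $F(X(w,w))>8$.

Now take $X=X(\frac14,\frac1{2500})$. Four of its inner products equal $0.0001$, two equal $-0.0004$, and the other four are at most $-\frac14$. Hence
$$F(X)\le4e^{0.004}+2e^{-0.016}+14e^{-10}<5.99 .$$
So $X$ has smaller energy than BP and than every square pyramid. ∎
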